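\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\tX}{\widetilde X}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Topological overlap and deformation of cochains]{The topological overlap problem, Ramanujan complexes and deformation of cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the finite quotients of the Bruhat--Tits building of a simple group of rank $r\geq 2$ are topological expanders in dimension $r$: every continuous map to $\R^r$ has a fibre that meets a fixed proportion of the chambers. In particular, Ramanujan complexes are topological expanders in their own dimension, for every residue field. The same conclusion holds for the finite covers of a closed locally symmetric manifold of a simple Lie group of rank $r\geq2$ and, with $r=2$, for the finite covers of any finite pure complex whose fundamental group has property (T). The main step is a linear filling inequality for the support of cochains. We obtain it by deforming a cochain to the trivial one, a step that has an analogue in the work of Gong, Wu and Yu on the Novikov conjecture.
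\end{abstract}

\tableofcontents

\section{Introduction}

A basic question about high-dimensional expansion is which complexes are forced to have a large fibre under every map to Euclidean space. Write $X(k)$ for the set of $k$-simplices of a finite simplicial complex $X$. A family of such complexes is a family of \emph{topological expanders in dimension $r$} if there is $c>0$ with the following property. For every member $X$ and every continuous map $f\colon X\to\R^r$, some point lies in the images of at least $c\,\#X(r)$ closed $r$-simplices.

Gromov \cite{Gro10} proved that full simplices have this property and asked for examples of bounded degree. The natural candidates are the finite quotients of Bruhat--Tits buildings, notably the Ramanujan complexes \cite{LSV05}, and their archimedean counterparts, the locally symmetric spaces of higher rank. The closest earlier results are the following.
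\begin{enumerate}
\item Ramanujan complexes with large residue field have the overlap property for maps that are affine on simplices (Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP12}).
\item The $2$-skeleta of $3$-dimensional Ramanujan complexes with large residue field are topological expanders (Kaufman, Kazhdan and Lubotzky \cite{KKL16}).
\item The same is true of the $r$-skeleta of $(r+1)$-dimensional Ramanujan complexes (Evra and Kaufman \cite{EK24}, with the criterion of \cite{DKW18}). The underlying inequalities hold for arbitrary coefficient groups \cite{DD24}.
\item The finite covers of a closed manifold with Kazhdan fundamental group satisfy a waist inequality in codimension two (Bader and Sauer \cite{BS24}). Fr\k{a}czyk and Lowe \cite{FL24} obtained waist and systolic estimates for certain locally symmetric spaces.
\end{enumerate}
Results (2) and (3) answer Gromov's existence question, but they lose one dimension. They leave open whether Ramanujan complexes are themselves topological expanders (see \cite{KKL16,EK24,Lub18}). To our knowledge this has remained unknown even in dimension two.

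We settle this problem together with its archimedean version. Let $r\geq2$, and let $\F$ be one of the following families.
\begin{itemize}
\item[(B)] Let $G$ be the group of $F$-points of an adjoint absolutely simple group of $F$-rank $r$ over a non-archimedean local field $F$. Let $\tX$ be its Bruhat--Tits building. The family $\F$ consists of all quotients $\Gamma\bs\tX$ by cocompact lattices $\Gamma<G$ whose nontrivial elements move every vertex by at least three edges. This condition ensures that the quotient is a simplicial complex.
\item[(R)] Let $G$ be a connected centre-free simple Lie group of real rank $r$, and let $\Gamma_0<G$ be a torsion-free cocompact lattice. Let $\tX$ be the symmetric space of $G$ with the lift of a fixed triangulation of its quotient by $\Gamma_0$. The family $\F$ consists of all quotients $\Gamma\bs\tX$ with $\Gamma$ of finite index in $\Gamma_0$.
\end{itemize}

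\begin{thm}\label{thm:main}
In both cases, $\F$ is a family of topological expanders in dimension $r$.
\end{thm}

Taking $G=\mathrm{PGL}_{r+1}(F)$ gives the statement about Ramanujan complexes, with no condition on the residue field. In case (B) the dimension is optimal, since a generic simplexwise affine map to $\R^{r+1}$ has bounded overlap. In case (R) the theorem has the following Riemannian form.

\begin{cor}\label{cor:waist}
In case \textup{(R)} there is $c>0$ such that, for every $M\in\F$, every continuous map $M\to\R^r$ has a fibre whose $1$-neighbourhood has volume at least $c\operatorname{vol}(M)$.
\end{cor}

In dimension two no geometric hypothesis is needed. The next theorem is the two-dimensional analogue of Margulis's construction of expander graphs from property (T).

\begin{thm}\label{thm:kazhdan}
Let $Y$ be a finite connected pure simplicial complex of dimension at least two whose fundamental group has property \textup{(T)}. Then the finite connected covers of $Y$ are topological expanders in dimension two.
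\end{thm}

Both theorems rest on filling inequalities. Let $|X|$ denote the number of vertices of $X$, and let $\|\alpha\|_0$ denote the number of simplices on which a cochain $\alpha$ is nonzero.

\begin{thm}\label{thm:filling}
In cases \textup{(B)} and \textup{(R)} there are $C,\eta>0$ such that the following hold for all $X\in\F$ and $1\leq k\leq r-1$.
\begin{enumerate}
\item For any abelian group $A$, every cocycle $z\in Z^k(X;A)$ with $\|z\|_0\leq\eta|X|$ is of the form $d\beta$ with $\|\beta\|_0\leq C\|z\|_0$.
\item For every $\alpha\in C^k(X;\R)$ there is $z\in Z^k(X;\R)$ with $\|\alpha-z\|_0\leq C\|d\alpha\|_0$.
\end{enumerate}
\end{thm}

The dimension lost in \cite{KKL16,EK24} is the dimension needed for part (2) with $k=r-1$. Local arguments show that a \emph{small} cochain with sparse coboundary can be corrected. To treat a large cochain, one applies them to its coboundary, and this requires simplices of one more dimension.

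Our way around this resembles an argument of Gong, Wu and Yu \cite{GWY21}. They meet an isometric action whose $K$-theory cannot be computed directly. They enlarge the space to a continuum product, where the action can be deformed to the trivial action while staying proper until the last moment, and they import the computation from the trivial end. Our argument with cochains is analogous. We enlarge the coefficients so that a given cochain is joined to zero by a path along which the support of its coboundary does not grow. Near zero the cochain is small and local arguments apply. These show that it cannot stop being small as it moves along the path.

The proofs use the following tools.
\begin{enumerate}
\item A deformation of integral $1$-cochains through the continuum product of the circle over the dual group of $\Z$ (Section~\ref{sec:kazhdan}). It is combined with the sum of squares criterion of Ozawa \cite{Oza16} and Bader and Nowak \cite{BN20}, and with the Fourier analysis of the linearity test of Blum, Luby and Rubinfeld \cite{BLR93}.
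\item A chain map that pushes simplices far out along geodesic rays and almost avoids a given sparse set (Section~\ref{sec:chain}). It is built from random cones in the spherical building at infinity, in the spirit of \cite{Gro10,LMM16}. Spheres of large radius take the place of the links used in \cite{KKL16,EK24,DD24}, which is why no thickness assumption is needed.
\item A linear deformation of real cochains (Section~\ref{sec:real}). In degree one this is the rescaling of affine actions used by Higson and Kasparov \cite{HK01}, of which the deformation in \cite{GWY21} is a curved analogue.
\end{enumerate}

Our constants depend on the family. We do not prove Theorem~\ref{thm:filling}(2) with coefficients in $\Z/2$ for $k=r-1$; real coefficients suffice for overlap. Corollary~\ref{cor:waist} concerns neighbourhoods of fibres, and we make no claim about the Hausdorff measure of the fibres themselves.

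Section~\ref{sec:prelim} fixes notation and states two known spectral estimates. Sections~\ref{sec:kazhdan}--\ref{sec:real} prove the filling inequalities, and Section~\ref{sec:proofs} deduces the main theorems. The appendix derives the spectral estimates from the literature.

\section{Preliminaries}\label{sec:prelim}

\subsection{Chains and cochains}
Chains have integer coefficients, and $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. For real or complex cochains, $\|\cdot\|_2$ is the $\ell^2$-norm for counting measure. Cochains on a quotient $\Gamma\bs\tX$ are identified with $\Gamma$-invariant cochains on $\tX$. We order the vertices of each finite complex, which orders and orients its simplices and their lifts.

The letter $C$ denotes positive constants that depend only on the family under discussion. Constants written $C_R$ may also depend on a radius $R$. Each family has bounded degree, so a member $X$ has at most $C|X|$ simplices.

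\subsection{Symmetric spaces and buildings}
In cases (B) and (R), let $\X$ be $\tX$ with its CAT(0) metric. The facts below are standard; see \cite{AB08,BH99,Tit79}.

The boundary of $\X$ is a spherical building $\Delta$ of dimension $r-1$. The group $G$ acts on it preserving types, and transitively on pairs consisting of an apartment and a chamber in it. We orient the simplices of $\Delta$ by ordering the types.

Given $R\geq1$, $x\in\X$ and $\xi\in\Delta$, let $p_x(\xi)$ be the point at distance $R$ from $x$ on the ray to $\xi$. Convexity of the metric gives
\begin{equation}\label{eq:convex}
d\big(p_x(\xi),p_y(\zeta)\big)\leq d(x,y)+R\,\angle(\xi,\zeta),
\end{equation}
where $\angle$ is the Tits angle.

In case (R), put $G^+=G$ and let $o\in\X$ be any point. In case (B), let $G^+$ be the image in $G$ of the $F$-points of the simply connected cover, and let $o$ be a special vertex. The stabilizer $K$ of $o$ in $G^+$ is compact and acts transitively on the chambers of $\Delta$. Let $\nu$ be the $K$-invariant probability measure on chambers. The density of $g_*\nu$ with respect to $\nu$ is bounded when $g$ ranges over a compact set.

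The complex $\tX$ is contractible, locally finite and cocompact. This gives the following \emph{filling property}. For each $\rho$ there is $\rho'$ such that a reduced cycle of $\ell^1$-norm at most $\rho$, lying in a ball of radius $\rho$, bounds a chain of $\ell^1$-norm at most $\rho'$ in the concentric ball of radius $\rho'$.

Fix $D_0$ larger than the diameters of all simplices, and such that every point of $\X$ is at distance less than $D_0$ from $G^+o$. For a vertex $v$ of $\tX$, put $W_v=\{g\in G: d(go,v)\leq D_0\}$. Let $m$ be Haar measure on $G$. The numbers $m(W_v)$ lie between two positive constants. Each $g\in G$ belongs to at least one and at most $C$ of the sets $W_v$. Hence, for $X=\Gamma\bs\tX\in\F$ and measurable $\phi\geq0$ on $\Gamma\bs G$,
\begin{equation}\label{eq:unfold}
\int_{\Gamma\bs G}\phi\,dm\leq\sum_{v\in X(0)}\int_{W_{\tilde v}}\phi\,dm\leq C\int_{\Gamma\bs G}\phi\,dm ,
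\end{equation}
where $\tilde v$ is any lift of $v$. In particular, $m(\Gamma\bs G)$ is comparable to $|X|$.

\subsection{Spectral estimates}
The next two statements are known. Their derivations are recalled in the appendix. We write $e_K$ for Haar probability measure on $K$.

\begin{prop}\label{prop:decay}
There are $C,c_0>0$ such that every unitary representation $\pi$ of $G^+$ without nonzero invariant vectors satisfies
\[
\|\pi(e_K)\pi(a)\pi(e_K)\|\leq Ce^{-c_0d(o,ao)}\qquad(a\in G^+).
\]
\end{prop}

\begin{prop}\label{prop:gap}
There is $C$ such that, for all $X\in\F$, $k\leq r-1$ and $\alpha\in C^k(X;\R)$, some $z\in Z^k(X;\R)$ satisfies $\|\alpha-z\|_2^2\leq C\|d\alpha\|_2^2$.
\end{prop}

\section{Continuum products and deformation of integral cochains}\label{sec:kazhdan}

In this section $Y$ is as in Theorem~\ref{thm:kazhdan}, $\Lambda=\pi_1(Y)$, and $X$ is a finite connected cover of $Y$. We use the vertex ordering lifted from $Y$. By property (T) there is $\lambda>0$, independent of $X$, such that
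\begin{equation}\label{eq:poincare}
\lambda\|u-\operatorname{mean}(u)\|_2^2\leq\|du\|_2^2\qquad(u\colon X(0)\to\C).
\end{equation}

\begin{constr}
Let $\T=\R/2\pi\Z$ carry Haar probability measure, and let $U\subset\C$ be the unit circle. The \emph{continuum product} $L^2(\T,U)$ is the space of measurable maps $\T\to U$ with the $L^2$-distance (cf.\ \cite{FS08,GWY21}). We embed $\Z$ in it by $n\mapsto(t\mapsto e^{int})$. Distinct integers are then at distance $\sqrt2$, so every $\alpha\in C^1(X;\Z)$ satisfies
\begin{equation}\label{eq:hamming}
2\|\alpha\|_0=\sum_{e\in X(1)}\int_\T|e^{it\alpha(e)}-1|^2\,dt .
\end{equation}
Thus $\alpha$ is replaced by the path of $\T$-valued cochains $t\alpha$, which starts at the trivial cochain.
\end{constr}

\begin{constr}
Let $\theta\in C^1(X;\T)$. For $u\colon X(0)\to\C$ and $w\colon X(1)\to\C$, put
\[
\nabla u(xy)=e^{i\theta(xy)}u(y)-u(x),\qquad
\nabla w(xyz)=e^{i\theta(xy)}w(yz)-w(xz)+w(xy).
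\]
Call a triangle \emph{flat} if $d\theta$ vanishes on it, and let $N(\theta)$ be the number of non-flat triangles. Then $\nabla\nabla u$ vanishes on flat triangles and is bounded by $2\max|u|$ on the others. Define
\[
\E(\theta)=\min\{\|\nabla u\|_2^2 : u\colon X(0)\to U\}.
\]
\end{constr}

\begin{lem}\label{lem:sos}
There are $\kappa,C>0$ such that, for all $X$, all $\theta$ and all $w\colon X(1)\to\C$ with $|w|\leq2$,
\[
\|\nabla w\|_2^2+\|\nabla^*w\|_2^2\geq\kappa\|w\|_2^2-CN(\theta).
\]
\end{lem}

\begin{proof}
The Laplacian $L=d^*d+dd^*$ on edges of the universal cover $\widetilde Y$ is a matrix over $\C\Lambda$. By property (T), $H^1(\Lambda,\pi)=0$ for every unitary representation $\pi$ \cite{BHV08}. So $L$ has no kernel in any unitary representation, and is therefore invertible over the maximal $C^*$-algebra. By the Positivstellensatz for matrices over group rings \cite{Oza16,BN20}, there are $\kappa>0$ and finitely many matrices $B_j$ over $\C\Lambda$ with
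\[
L-\kappa=\sum_jB_j^*B_j .
\]

Regard each $B_j$ as a $\Lambda$-invariant kernel of finite range on the edges of $\widetilde Y$. For each nonzero entry choose, equivariantly, an edge path between the initial vertices of the two edges. Multiply the entry by the product of $e^{i\theta}$ along this path. This gives operators $B_j^\theta$ on $1$-cochains of $X$. The operator
\[
Q=\nabla^*\nabla+\nabla\nabla^*-\kappa-\sum_j(B_j^\theta)^*B_j^\theta
\]
comes from a kernel on $\widetilde Y$ whose entries and range are bounded independently of $X$ and $\theta$.

The row of $Q$ at an edge $e$ involves only paths in a ball of fixed radius about $e$. Every loop in that ball is null-homotopic in a concentric ball of some fixed radius $\rho$. If all triangles in the larger ball are flat, then $\theta$ is a coboundary on the smaller one. There the twisted kernels are conjugate to the untwisted ones by a single diagonal unitary, so the row vanishes. Hence $Q$ has at most $CN(\theta)$ nonzero rows on $X$, and $|\langle Qw,w\rangle|\leq CN(\theta)$.
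\end{proof}

\begin{lem}\label{lem:jump}
There are $\eta,C_1>0$ such that $\E(\theta)\leq\eta|X|$ implies $\E(\theta)\leq C_1N(\theta)$.
\end{lem}

\begin{proof}
Let $u$ attain $\E(\theta)$. Put $u_s=e^{-s\nabla^*\nabla}u$ and $E(s)=\|\nabla u_s\|_2^2$. The entries of $e^{-s\nabla^*\nabla}$ are dominated in absolute value by those of the stochastic matrix $e^{-sd^*d}$, so $|u_s|\leq1$. Applying Lemma~\ref{lem:sos} to $w=\nabla u_s$ gives
\[
E'(s)=-2\|\nabla^*\nabla u_s\|_2^2\leq-2\kappa E(s)+CN(\theta).
\]
Therefore
\begin{equation}\label{eq:heat}
E(s)\leq e^{-2\kappa s}\E(\theta)+CN(\theta).
\end{equation}

Since $E$ is non-increasing, $\|u_s\|_2^2\geq|X|-2s\E(\theta)$. Suppose that $s\eta\leq1/8$. Then the mean of $|u_s|$ is at least the mean of $|u_s|^2$, which is at least $3/4$. Also $\|d|u_s|\|_2^2\leq E(s)$. By \eqref{eq:poincare}, at most $16E(s)/\lambda$ vertices satisfy $|u_s|<1/2$.

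Put $u'=u_s/|u_s|$, with the value $1$ where $u_s=0$. On an edge with $|u_s|\geq1/2$ at both ends we have $|\nabla u'|\leq2|\nabla u_s|$. On any other edge $|\nabla u'|\leq2$. Hence
\[
\E(\theta)\leq\|\nabla u'\|_2^2\leq C'E(s),
\]
with $C'$ independent of $s$. Choose $s>0$ with $C'e^{-2\kappa s}\leq1/2$, put $\eta=1/(8s)$, and apply \eqref{eq:heat}.
\end{proof}

\begin{prop}\label{prop:integral}
There is $C$ such that, for every $X$ and every $\alpha\in C^1(X;\Z)$, some $\beta\in C^0(X;\Z)$ satisfies $\|\alpha-d\beta\|_0\leq C\|d\alpha\|_0$.
\end{prop}

\begin{proof}
Put $\varepsilon=\|d\alpha\|_0$. If $C_1\varepsilon\geq\eta|X|$, take $\beta=0$. Assume that $C_1\varepsilon<\eta|X|$.

We have $N(t\alpha)\leq\varepsilon$ for all $t\in\T$. The continuous function $t\mapsto\E(t\alpha)$ vanishes at $0$, and by Lemma~\ref{lem:jump} it takes no value in $(C_1\varepsilon,\eta|X|]$. It is therefore bounded by $C_1\varepsilon$ along the whole deformation. Choose minimizers $u_t\colon X(0)\to U$ depending measurably on $t$.

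It remains to move this section of the continuum product back into $\Z$. For $s,t\in\T$ put $v_{s,t}=u_{s+t}\overline{u_su_t}$. The phases cancel along each edge, so $\|dv_{s,t}\|_2^2\leq9C_1\varepsilon$. By \eqref{eq:poincare},
\[
\frac1{|X|}\sum_{x,x_0}|v_{s,t}(x)-v_{s,t}(x_0)|^2\leq C\varepsilon .
\]
Integrate over $s$ and $t$. For a suitable vertex $x_0$, the functions $\psi_x(t)=u_t(x)\overline{u_t(x_0)}$ then satisfy
\[
\sum_x\iint|\psi_x(s+t)-\psi_x(s)\psi_x(t)|^2\,ds\,dt\leq C\varepsilon .
\]

For any measurable $\psi\colon\T\to U$, Fourier expansion gives
\begin{align*}
\iint|\psi(s+t)-\psi(s)\psi(t)|^2\,ds\,dt
&=\sum_{n\in\Z}|\hat\psi(n)|^2\big(2-2\operatorname{Re}\hat\psi(n)\big)\\
&=\sum_{n\in\Z}|\hat\psi(n)|^2\int|\psi(t)-e^{int}|^2\,dt .
\end{align*}
The weights $|\hat\psi(n)|^2$ sum to $1$. So there are integers $\beta(x)$ with
\[
\sum_x\int|\psi_x(t)-e^{-it\beta(x)}|^2\,dt\leq C\varepsilon .
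\]
For each edge $xy$,
\[
|e^{it(\alpha-d\beta)(xy)}-1|\leq|e^{it\alpha(xy)}u_t(y)-u_t(x)|+|\psi_x(t)-e^{-it\beta(x)}|+|\psi_y(t)-e^{-it\beta(y)}| .
\]
Square, integrate, sum over the edges, and apply \eqref{eq:hamming} to $\alpha-d\beta$.
\end{proof}

\section{A chain map associated to a sparse set of simplices}\label{sec:chain}

We return to cases (B) and (R). The aim of this section is the following statement.

\begin{prop}\label{prop:avoid}
There are $a,c_0,C>0$, and for every $R\geq1$ there are $\eta_R,D_R>0$, with the following property. Let $X=\Gamma\bs\tX\in\F$, and let $S$ be a set of simplices of $X$ with $\#S\leq\eta_R|X|$. Then there are $\Gamma$-equivariant homomorphisms
\[
\Phi\colon C_k(\tX)\to C_k(\tX),\qquad h\colon C_k(\tX)\to C_{k+1}(\tX)\qquad(0\leq k\leq r-1)
\]
such that:
\begin{enumerate}
\item $1-\Phi=\partial h+h\partial$, and $h\sigma$ lies within distance $D_R$ of $\sigma$;
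\item $\|\Phi\sigma\|_1\leq CR^a$ for every simplex $\sigma$;
\item for all but at most $Ce^{-c_0R}\#S$ orbits of simplices $\sigma$, the chain $\Phi\sigma$ contains no lift of a member of $S$.
\end{enumerate}
\end{prop}

What matters later is that the cost in (2) is polynomial in $R$, while the gain in (3) is exponential. We begin with cones at infinity. The chain complex of $\Delta$ is augmented, with the empty simplex in degree $-1$.

\begin{lem}\label{lem:cone}
For each chamber $\omega$ of $\Delta$ there are homomorphisms
\[
T_\omega\colon C_j(\Delta)\to C_{j+1}(\Delta)\qquad(-1\leq j\leq r-2)
\]
with $\partial T_\omega+T_\omega\partial=1$. They satisfy $\|T_\omega\tau\|_1\leq C$ for all simplices $\tau$, and $T_{g\omega}g=gT_\omega$ for all $g\in G$.
\end{lem}

\begin{proof}
Fix a chamber $\omega_0$, an apartment $A_0$ containing it, and an interior point $\xi$ of $\omega_0$. For a simplex $\tau$ of $A_0$, let $B_\tau$ be the intersection of all apartments containing $\omega_0$ and $\tau$. This subcomplex of $A_0$ contains $B_{\tau'}$ for each face $\tau'$ of $\tau$. It also contains the geodesic from $\xi$ to any of its points that is not antipodal to $\xi$.

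If $B_\tau$ misses the antipode of $\xi$, it is therefore contractible. Otherwise it contains a neighbourhood of the antipode in $A_0$, and so it equals the $(r-1)$-sphere $A_0$. In both cases its reduced homology vanishes in degrees at most $r-2$. By induction on dimension we can choose chains $T\tau$ in $B_\tau$ with $\partial T\tau=\tau-T\partial\tau$. Only finitely many choices are made.

Every pair $(\omega,\tau)$ has the form $(g\omega_0,g\tau_0)$ with $\tau_0$ in $A_0$. Put $T_\omega\tau=gT\tau_0$. To see that this is well defined, recall that the retraction of $\Delta$ onto $A_0$ centred at $\omega_0$ is invariant under the stabilizer of $\omega_0$. This shows that $\tau_0$ is unique. It also shows that an element fixing $\omega_0$ and $\tau_0$, which preserves $B_{\tau_0}$, fixes $B_{\tau_0}$ pointwise. The required properties follow.
\end{proof}

The chain $T_\omega\tau$ is a Borel function of $(\omega,\tau)$, since it is equivariant and there are finitely many orbits of pairs.

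\begin{constr}\label{constr:phi}
Fix $R\geq1$ and $X=\Gamma\bs\tX\in\F$. Suppose we are given a $\Gamma$-equivariant family of chambers $\omega_\sigma$ of $\Delta$, indexed by the simplices $\sigma$ of $\tX$ of dimension at most $r-1$. Define
\[
\Omega(\varnothing)=\varnothing,\qquad \Omega(\sigma)=T_{\omega_\sigma}\Omega(\partial\sigma).
\]
By Lemma~\ref{lem:cone}, $\Omega$ is an augmentation-preserving chain map to $C_*(\Delta)$ in degrees at most $r-1$, and $\|\Omega(\sigma)\|_1\leq C$. The chain $\Omega(\sigma)$ is a $G$-equivariant function of the chambers $\omega_\tau$ with $\tau\subseteq\sigma$.

Identify the model chamber with a Euclidean simplex by radial projection, and subdivide it barycentrically until the simplices have angular diameter at most $1/R$. This takes $O(1+\log R)$ rounds. So the result has at most $CR^a$ simplices, for some fixed $a$. Pulling it back by the type map gives a $G$-invariant subdivision $\Delta'$ of $\Delta$, with subdivision chain map $\operatorname{sd}$.

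By \eqref{eq:convex}, if $\sigma$ is a simplex of $\tX$ and $\tau$ is a simplex of $\Delta'$, then the points $p_v(\xi)$ with $v\in\sigma$ and $\xi\in\tau$ form a set of diameter at most $D_0+1$. The group $\Gamma$ acts freely on the pairs $(\sigma,\tau)$. We can therefore construct an equivariant chain map
\[
\Pi\colon C_*(\tX)\otimes C_*(\Delta')\to C_*(\tX)
\]
in total degrees at most $r-1$ as follows. Send $v\otimes\xi$ to a vertex within $D_0$ of $p_v(\xi)$, and extend inductively using the filling property. Then $\|\Pi(\sigma\otimes\tau)\|_1\leq C$, and $\Pi(\sigma\otimes\tau)$ lies within a distance $D$ of each of the points $p_v(\xi)$. Both $C$ and $D$ are independent of $R$.

Finally, for $\sigma=[v_0,\dots,v_k]$ put
\[
\Phi\sigma=\sum_{i=0}^k\Pi\big([v_0,\dots,v_i]\otimes\operatorname{sd}\Omega[v_i,\dots,v_k]\big).
\]
This is the composite of the Alexander--Whitney map, $1\otimes\operatorname{sd}\Omega$ and $\Pi$. It is thus an equivariant augmentation-preserving chain map. It satisfies $\|\Phi\sigma\|_1\leq CR^a$, and $\Phi\sigma$ lies within $R+D$ of $v_0$. Filling the cycles $\sigma-\Phi\sigma-h\partial\sigma$ inductively gives an equivariant homotopy $h$ whose range $D_R$ depends only on $R$.
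\end{constr}

\begin{proof}[Proof of Proposition~\ref{prop:avoid}]
Construction~\ref{constr:phi} gives (1) and (2) for any choice of the chambers. We obtain (3) by a random choice.

For each simplex of $X$ of dimension at most $r-1$, pick a lift $\tau$ and an element $g_\tau\in W_v$, where $v$ is a vertex of $\tau$. Choose $\omega_\tau$ with law $(g_\tau)_*\nu$, independently for different simplices of $X$, and extend equivariantly. The faces of any one simplex of $\tX$ lie in distinct orbits, so their chambers are independent.

Let $\widetilde S\subseteq\X$ be the union of the lifts of the members of $S$. For $\sigma=[v_0,\dots,v_k]$, let $E_\sigma$ be the following event:
\begin{quote}
for some face $\tau$ of $\sigma$ and some vertex $\xi$ of a simplex in $\operatorname{sd}\Omega(\tau)$, the point $p_{v_0}(\xi)$ is within distance $D$ of $\widetilde S$.
\end{quote}
It depends only on the orbit of $\sigma$. If it does not occur, then $\Phi\sigma$ contains no lift of a member of $S$.

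\emph{Step 1: the probability of $E_\sigma$.}
Let $\xi_1,\dots,\xi_J$ be the vertices of $\Delta'$ in a fixed chamber of $\Delta$, so that $J\leq CR^a$. Choose $a_j\in G^+$ with $d(a_jo,p_o(\xi_j))\leq D_0$. Let $b$ be the indicator function on $\Gamma\bs G$ of the condition $d(go,\widetilde S)\leq D+2D_0$, and put
\[
Mb(g)=\sum_{j=1}^J\int_Kb(gka_j)\,dk .
\]
We claim that
\begin{equation}\label{eq:prob}
\mathbb P(E_\sigma)\leq C\,Mb(g)\qquad\text{for every }g\in W_{v_0}.
\end{equation}

The joint law of the chambers $\omega_\tau$, $\tau\subseteq\sigma$, is at most $C$ times the product of copies of $g_*\nu$. So we may compute with this product law. It is invariant under the diagonal action of $gKg^{-1}$. We may thus fix the chambers and move them all by $gkg^{-1}$, where $k\in K$ is uniformly distributed. The chains $\Omega(\tau)$ move by the same element.

These chains contain at most $C$ simplices of $\Delta$ in total. Hence, for each $j$, their subdivisions have at most $C$ vertices of the same type as $\xi_j$. After the move, each such vertex is distributed as $gk\xi_j$. By \eqref{eq:convex},
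\[
d\big(p_{v_0}(gk\xi_j),\,gka_jo\big)\leq2D_0 .
\]
So $b(gka_j)=1$ whenever $p_{v_0}(gk\xi_j)$ is within $D$ of $\widetilde S$. A union bound proves \eqref{eq:prob}.

\emph{Step 2: few of these probabilities are large.}
Let $n_0$ bound the number of simplices of $X$ that meet a given simplex. Call $\sigma$ \emph{heavy} if $\mathbb P(E_\sigma)>1/(4n_0)$. By \eqref{eq:prob} and \eqref{eq:unfold}, there is a constant $p_1>0$ such that the number of heavy simplices of $X$ is at most $C\,m\{Mb>p_1\}$.

By \eqref{eq:unfold} we have $\|b\|_2^2=\int b\,dm\leq C\#S$. Write $b=b_0+b_1$, where $b_0$ is the orthogonal projection of $b$ onto the $G^+$-invariant functions in $L^2(\Gamma\bs G)$. Let $G_o$ be the stabilizer of $o$ in $G$. It fixes $b$ and normalizes $G^+$, so $b_0$ is invariant under $G^+G_o$. This subgroup has finite index in $G$. Hence $b_0$ is bounded by this index times the mean of $b$, and
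\[
Mb_0=Jb_0\leq CR^a\,\#S/|X|\leq p_1/2,
\]
provided that $\eta_R$ is small enough.

The function $b_1$ is $K$-invariant, and $d(o,a_jo)\geq R-D_0$. Proposition~\ref{prop:decay} gives $\|Mb_1\|_2\leq CR^ae^{-c_0R}\|b\|_2$. By Chebyshev's inequality,
\[
m\{Mb>p_1\}\leq m\{|Mb_1|>p_1/2\}\leq CR^{2a}e^{-2c_0R}\#S\leq Ce^{-c_0R}\#S .
\]

\emph{Step 3: avoiding the remaining events.}
The event $E_\sigma$ is independent of the whole collection of events belonging to simplices of $X$ disjoint from $\sigma$. We apply the Lov\'asz local lemma \cite{AS16}: if each of finitely many events has probability at most $1/(4n_0)$ and is independent of the collection of all but at most $n_0$ of the others, then with positive probability none of them occurs. So there is a choice of chambers for which $E_\sigma$ fails for every non-heavy $\sigma$. With Step 2, this proves (3).
\end{proof}

For a cochain $\alpha$ of degree $k\leq r-1$ on $X$, with any coefficients, Proposition~\ref{prop:avoid}(1) gives
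\begin{equation}\label{eq:homotopy}
\alpha-d(h^*\alpha)=\Phi^*\alpha+h^*(d\alpha).
\end{equation}
Since $h$ has range $D_R$, we also have $\|h^*\gamma\|_0\leq C_R\|\gamma\|_0$ for every cochain $\gamma$ of degree at most $r$.

\begin{cor}\label{cor:small}
Theorem~\ref{thm:filling}(1) holds.
\end{cor}

\begin{proof}
Fix $R$ so that the factor $Ce^{-c_0R}$ in Proposition~\ref{prop:avoid}(3) is at most $1/2$. Let $z$ be a cocycle with $\|z\|_0\leq\eta_R|X|$, and take $S$ to be its support. By \eqref{eq:homotopy}, $z=d(h^*z)+\Phi^*z$. Here $\Phi^*z$ is a cocycle with $\|\Phi^*z\|_0\leq\|z\|_0/2$, and $\|h^*z\|_0\leq C_R\|z\|_0$.

Repeat the argument with $\Phi^*z$, choosing new maps $\Phi$ and $h$. After finitely many steps the remaining cocycle is zero. The sum of the primitives is supported on at most $2C_R\|z\|_0$ simplices.
\end{proof}

\section{Deformation of real cochains}\label{sec:real}

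Fix $X\in\F$, $1\leq k\leq r-1$ and $\alpha\in C^k(X;\R)$, and put $\varepsilon=\|d\alpha\|_0$. We join $\alpha$ to zero by the path $t\alpha$. Along it we measure the distance to the cocycles while ignoring errors of size at most one:
\[
q(t)=\min_{z\in Z^k(X;\R)}\#\{\sigma\in X(k):|t\alpha(\sigma)-z(\sigma)|>1\}.
\]
Then $q(t)=0$ for all small $t$, whatever the support of $\alpha$ may be. The next lemma plays the role of Lemma~\ref{lem:jump}.

\begin{lem}\label{lem:double}
There are $\eta,C_2>0$, depending only on $\F$, such that for all $t>0$
\[
q(t)\leq\eta|X|\quad\Longrightarrow\quad q(2t)\leq\tfrac12q(t)+C_2\varepsilon .
\]
\end{lem}

\begin{proof}
The radius $R$ is chosen at the end, and we put $\eta=\eta_R$. Let $z$ attain $q(t)$, put $\alpha_1=t\alpha-z$, and let $S=\{\sigma:|\alpha_1(\sigma)|>1\}$. Apply Proposition~\ref{prop:avoid} to $S$. By \eqref{eq:homotopy}, the cochain
\[
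\alpha_2=\Phi^*\alpha_1+h^*(d\alpha_1)
\]
differs from $t\alpha$ by a cocycle. In particular $\|d\alpha_2\|_0=\varepsilon$.

Let $S'$ consist of the $k$-simplices $\sigma$ for which $\Phi\sigma$ contains a lift of a member of $S$, or $h^*(d\alpha_1)(\sigma)\neq0$. Then
\[
\#S'\leq Ce^{-c_0R}q(t)+C_R\varepsilon .
\]
For $\sigma\notin S'$ we have $|\alpha_2(\sigma)|\leq\|\Phi\sigma\|_1\leq CR^a$.

Let $\alpha_3$ equal $\alpha_2$ outside $S'$ and vanish on $S'$. Its coboundary is bounded by $CR^a$ everywhere. It vanishes outside the support of $d\alpha$ and the cofaces of the members of $S'$. By Proposition~\ref{prop:gap}, there is a cocycle $z'$ with
\[
\|\alpha_3-z'\|_2^2\leq CR^{2a}(\varepsilon+\#S').
\]
So $|\alpha_2-z'|\leq1/2$ outside a set of at most $\#S'+4\|\alpha_3-z'\|_2^2$ simplices. Since $2(\alpha_2-z')$ differs from $2t\alpha$ by a cocycle,
\[
q(2t)\leq CR^{2a}e^{-c_0R}q(t)+C_R\varepsilon .
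\]
The constant $C$ does not depend on $R$. Choose $R$ so that the first coefficient is at most $1/2$.
\end{proof}

\begin{prop}\label{prop:real}
Theorem~\ref{thm:filling}(2) holds.
\end{prop}

\begin{proof}
If $2C_2\varepsilon>\eta|X|$, take $z=0$, since $\|\alpha\|_0\leq C|X|$. Otherwise choose $t_0>0$ with $q(t_0)=0$. Lemma~\ref{lem:double} and induction give $q(2^nt_0)\leq2C_2\varepsilon$ for all $n\geq0$.

Thus for each $n$ there is a set $S_n$ of at most $2C_2\varepsilon$ simplices outside which $\alpha$ is within $2^{-n}/t_0$ of a cocycle. As $X$ is finite, one set $S_\infty$ occurs for infinitely many $n$. The restrictions of cocycles to the complement of $S_\infty$ form a linear subspace of a finite-dimensional space, and this subspace is closed. Hence $\alpha$ agrees with a cocycle outside $S_\infty$.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proofs}

Theorem~\ref{thm:filling} is the combination of Corollary~\ref{cor:small} and Proposition~\ref{prop:real}. The passage from filling to overlap is due to Gromov \cite{Gro10}; see also \cite{DKW18}. It is usually written modulo two, so we give a proof for the coefficients we need.

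\begin{lem}\label{lem:overlap}
Let $A$ be $\Z$ or $\R$, let $C\geq1$ and $\eta>0$, and let $X$ be a finite connected pure complex of dimension $r$. Assume that:
\begin{enumerate}
\item[(a)] every coboundary $z\in C^r(X;A)$ is of the form $d\beta$ with $\|\beta\|_0\leq C\|z\|_0$;
\item[(b)] for $1\leq j\leq r-1$, every $z\in Z^j(X;A)$ with $\|z\|_0\leq\eta|X|$ is of the form $d\beta$ with $\|\beta\|_0\leq C\|z\|_0$.
\end{enumerate}
Then for every continuous $f\colon X\to\R^r$, some point lies in the images of at least $c|X|$ closed $r$-simplices, where $c>0$ depends only on $r$, $C$ and $\eta$.
\end{lem}

\begin{proof}
Suppose that every point lies in the images of at most $n$ closed $r$-simplices. By purity, it lies in the images of at most $n'=2^{r+1}n$ simplices of any dimension. By compactness there is $\delta>0$ such that every ball of radius $\delta$ meets the images of at most $n'$ simplices.

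Regard $f$ as a map to a flat torus $T$ much larger than $f(X)$. Triangulate $T$ by a standard subdivided cubical grid of mesh less than $\delta/3$. Each simplex of $T$ has at most $\ell$ cofaces, where $\ell\geq1$ depends only on $r$.

A simplicial approximation of $f$ on a subdivision of $X$ induces a cochain map $f^\sharp\colon C^*(T;A)\to C^*(X;A)$ with $f^\sharp1=1$. Let $\tau^*$ be the basic cochain of a simplex $\tau$ of $T$. If $f^\sharp\tau^*$ is nonzero on $\sigma$, then $\tau$ lies within $\delta/3$ of $f(\sigma)$. Hence $\|f^\sharp\tau^*\|_0\leq n'$.

Put $n_r=n'$ and $n_{j-1}=n'+\ell Cn_j$. Suppose that $n_0<\min(\eta,1)|X|$. By descending induction on $j\geq1$ we construct homomorphisms $P\colon C^j(T;A)\to C^{j-1}(X;A)$ with
\[
f^\sharp=dP+Pd,\qquad\|P\tau^*\|_0\leq Cn_j .
\]

For $j=r$, the cochain $\tau^*$ is cohomologous, up to sign, to the basic cochain of an $r$-simplex far from $f(X)$. So $f^\sharp\tau^*$ is a coboundary, and (a) provides $P\tau^*$.

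For $j<r$, the inductive hypothesis shows that $f^\sharp\tau^*-Pd\tau^*$ is a cocycle. It is supported on at most $n_j\leq n_0$ simplices. If $j\geq1$, then (b) provides $P\tau^*$. If $j=0$, this cocycle is a constant function that vanishes somewhere, so it is zero.

Summing the last identity over the vertices of $T$ gives $1=f^\sharp1=Pd1=0$, a contradiction. Thus $n_0\geq\min(\eta,1)|X|$, and $n_0$ is a fixed multiple of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:overlap} with $A=\R$ to the $r$-skeleton of $X\in\F$. Condition (b) is Theorem~\ref{thm:filling}(1). For (a), write the given coboundary as $d\alpha$ and subtract from $\alpha$ the cocycle provided by Theorem~\ref{thm:filling}(2). Finally, $\#X(r)\leq C|X|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:waist}]
By Theorem~\ref{thm:main}, some fibre meets at least $c|M|$ simplices. A ball of radius $2$ meets boundedly many simplices, so this fibre contains at least $c'|M|$ points at mutual distances at least $2$. The open unit balls about them are disjoint, and their volumes are bounded below because $M$ covers a fixed closed manifold. Since $\operatorname{vol}(M)$ is proportional to $|M|$, the result follows.
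\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kazhdan}]
Apply Lemma~\ref{lem:overlap} with $A=\Z$ and $r=2$ to the $2$-skeleton of a finite connected cover $X$ of $Y$. Condition (a) follows from Proposition~\ref{prop:integral}.

That proposition also shows that every integral $1$-cocycle $z$ is a coboundary $d\beta$. Subtract a constant so that the largest level set of $\beta$ is its zero set. Every other level set $W$ has at most $|X|/2$ vertices. By \eqref{eq:poincare}, at least $\lambda\#W/2$ edges leave $W$, and they all belong to the support of $z$. Summing over $W$ gives $\|\beta\|_0\leq4\|z\|_0/\lambda$, which proves (b).
\end{proof}

\section{Appendix: the spectral estimates}

The group $G^+$ has property (T) \cite{BHV08}, and so does $\Gamma_0$ in case (R). We use ultraproducts of unitary representations only for totally disconnected groups, and only on the closed span of the vectors fixed by open subgroups, where the action is continuous. By property (T), an ultraproduct of representations without nonzero invariant vectors again has none.

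\begin{proof}[Proof of Proposition~\ref{prop:decay}]
In case (R) this is due to Cowling \cite{Cow79}. Oh \cite{Oh02} gives explicit bounds in both cases when the characteristic is not two. We recall an argument for case (B) that works in every characteristic. It suffices to treat the direct sum $\pi$ of all cyclic unitary representations without invariant vectors.

Let $I\subseteq K$ be an Iwahori subgroup. Let $Z^+$ be the corresponding dominant cone in the centralizer of a maximal split torus, so that $G^+=KZ^+K$ \cite{Tit79}. By the Iwahori factorization, the contractions $P_a=\pi(e_I)\pi(a)\pi(e_I)$ satisfy $P_aP_{a'}=P_{aa'}$ for $a,a'\in Z^+$. They depend only on the class of $a$ in a finitely generated commutative monoid, whose nontrivial elements have unbounded powers in $G^+$.

Suppose that $P_a$ has spectral radius one for a nontrivial generator $a$. Then an ultrapower of $\pi$ contains an $I$-fixed unit vector $v$ with $P_av=\zeta v$ and $|\zeta|=1$. This forces $\pi(a)v=\zeta v$. But by the Howe--Moore theorem \cite{HM79}, the matrix coefficients of a representation without invariant vectors vanish at infinity, a contradiction.

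So all the generators have spectral radius less than one, and $\|P_a\|$ decays exponentially in $d(o,ao)$. Since $\pi(e_K)\pi(a)\pi(e_K)=\pi(e_K)P_a\pi(e_K)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
The input is the vanishing theorem of Casselman \cite{Cas74}, Borel--Wallach \cite{BW00} and Zuckerman \cite{Zuc78}: $H^k_c(G^+,V)=0$ for $k<r$ and every nontrivial irreducible unitary representation $V$.

Put $H=G^+$ in case (B) and $H=\Gamma_0$ in case (R). By direct integral decomposition and Shapiro's lemma \cite{Gui80}, the reduced cohomology $\overline H^k(H,V)$ vanishes for $k<r$ and every unitary representation $V$ of $H$ without invariant vectors (see also \cite{BS23}). Equivalently, there is no nonzero $H$-equivariant harmonic $k$-cochain on $\tX$ with values in $V$.

If the proposition fails, there are $X_i=\Gamma_i\bs\tX\in\F$ and nonzero $k$-cochains $\alpha_i$ on $X_i$ that are eigenvectors of the Laplacian with eigenvalues $0<\lambda_i\to0$. Let $V_i$ be $L^2(\Gamma_i\bs G)$ in case (B) and $\ell^2(\Gamma_i\bs\Gamma_0)$ in case (R). The formula $\hat\alpha_i(\sigma)(g)=\alpha_i(g\sigma)$ defines an $H$-equivariant $V_i$-valued cochain on $\tX$ with the same eigenvalue.

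On equivariant cochains with values in $V_i^H$, the Laplacian is given by one fixed finite matrix, since $H$ has finitely many orbits of simplices. So for large $i$ the cochain $\hat\alpha_i$ takes values in the orthogonal complement of $V_i^H$. Normalizing and passing to an ultraproduct gives a nonzero equivariant harmonic $k$-cochain with values in a representation without invariant vectors. This is a contradiction.
\end{proof}

\end{document}
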